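\documentclass{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathbb G}
\newcommand{\V}{\mathsf V}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The boundary of the Gelfand--Tsetlin graph with non-integrable weights and universality of non-colliding Jacobi processes.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the nonnegative part of the Gelfand--Tsetlin graph with edge weights from an infinite-dimensional family. The family contains the weights $\prod_i f(\mu_i-\lambda_i)$ with an arbitrary log-concave $f$, for which no symmetric functions or determinantal formulas are available.

We prove that the Edrei--Thoma theorem holds for all these weights: nondegenerate extreme coherent systems are parametrized by the frequencies of rows, of columns and of the size. This describes all positive harmonic functions of infinitely many ordered random walks with log-concave steps.

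For every such $f$, the up--down chains attached to the Jacobi ensemble converge to the same non-colliding Jacobi process.
\end{abstract}

\section*{Introduction}
This paper grew out of Gorin's construction \cite{G} of non-colliding Jacobi processes from Markov chains on the Gelfand--Tsetlin graph. These processes live on finite-dimensional faces of the boundary of the graph. The dynamics on the whole boundary, asked for in \cite{G}, was later constructed by Borodin and Olshanski \cite{BO1}.

The boundary itself is described by a classical theorem. Extreme coherent systems are labelled by the asymptotic frequencies of the rows, the columns and the size of a Young diagram. For nonnegative signatures this is the classification of one-sided totally positive sequences \cite{ASW,Ed}, which is equivalent to Thoma's theorem \cite{Th}. For all signatures it is the classification of characters of $U(\infty)$, see \cite{Vo,VK82,BO2}. Analogues are known for Jack weights \cite{KOO,OO}, for $q$--weights \cite{G2,Cu} and for Macdonald weights on the Young graph \cite{Ma}. In all these cases the paths are counted by symmetric polynomials, and the proofs depend on this.

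A path in the graph is also a growing family of non-intersecting random walks. Our goal is to show that the form of the boundary does not depend on the exact solvability of these walks. We allow an arbitrary penalty for each pair of comparable cells added to the diagram in one step. This covers interlacing walks and ordered walks with an arbitrary log-concave law of jumps. For all such weights we find the nondegenerate extreme coherent systems and all the sequences of diagrams that approximate them (Theorem \ref{main}). We also prove that the limit theorem of \cite{G} is universal (Theorem \ref{jacobi}).

The proof is based on \emph{idle} steps, at which the diagram does not change. A correlation inequality bounds the distance between two path measures with nested endpoints in terms of their probabilities of idle steps. Although the model is not solvable, we can compute the limit of these probabilities exactly. The main difficulty is the parameter $\gamma$, the mass carried by rows and columns of length $o(N)$. A multiscale estimate shows that under a limit measure this mass sits in rows and columns of length $O(\sqrt N)$. At that scale we compare the model with standard Young tableaux and use a theorem of Biane \cite{Bi}.

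The closest earlier argument is that of Bufetov and Gorin \cite{BG}, who derived Thoma's theorem from stochastic monotonicity. They use the dominance order, Weyl's dimension formula and the explicit extreme measures, none of which we have here. Comparison of non-intersecting paths with simpler ones through monotone couplings is standard in the theory of line ensembles \cite{CH}. Correlation inequalities were applied to unweighted order polynomials in \cite{CPP}. For finitely many ordered walks, and for walks in cones, harmonic functions and Martin boundaries were studied in \cite{EK,DW,DRTW,IR}.

We treat only nonnegative signatures; a two-sided version remains open. When some weights vanish, there are also degenerate coherent systems, in which no step is ever idle. We do not classify them, and an example in Section 2 shows that frequencies do not suffice for this.

In Section 1 we introduce the graphs, and in Section 2 we state the main theorem. Sections 3--6 are preparatory: they deal with monotonicity, the motion of rows, idle steps and the shape of a typical diagram. In Section 7 we prove the main theorem and interpret it in terms of Doob $h$--transforms. Section 8 is devoted to the up--down chains. Estimates for a single random walk are collected in the Appendix.

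\section{Weighted Gelfand--Tsetlin graphs}

We identify a partition $\lambda$ with its Young diagram, the set of cells $(i,j)$ with $1\le j\le\lambda_i$. The column lengths are denoted by $\lambda'_j$. For distinct cells we write $x<y$ if both coordinates of $y-x$ are nonnegative.

Fix an arbitrary function $\eps:\mathbb Z_{\ge0}^2\setminus\{(0,0)\}\to[0,1]$. For a finite set of cells $\theta$ put
$$
 w(\theta)=\prod_{x,y\in\theta:\ x<y}\eps(y-x).
$$
This weight is invariant under translations and under the rotation by $180^\circ$. It satisfies
\begin{equation}\label{sub}
 w(\theta\sqcup\tilde\theta)\le w(\theta)\,w(\tilde\theta).
\end{equation}
Let $f(m)$ and $g(m)$ be the weights of a row and of a column of length $m$. Since $f(m+1)/f(m)=\eps(0,1)\cdots\eps(0,m)$, the sequence $f$ can be any log-concave sequence with $f(0)=f(1)=1$ and no internal zeros. The same holds for $g$. In a horizontal strip $\mu/\lambda$ comparable cells lie in the same row, so its weight is $\prod_if(\mu_i-\lambda_i)$. Transposition preserves our class of weights, so every statement about rows has a counterpart for columns.

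A \emph{path} is a sequence of diagrams $\lambda(0)\subset\lambda(1)\subset\cdots$, and its weight is $\prod_n w(\lambda(n)/\lambda(n-1))$. Step $n$ is \emph{idle} if $\lambda(n)=\lambda(n-1)$. Let $Z_N(\Lambda/\kappa)$ be the total weight of the paths with $N$ steps from $\kappa$ to $\Lambda$. If it is positive, the normalized weights form a probability measure, which we call a \emph{bridge}. For $\kappa=\emptyset$ we write $Z_N(\Lambda)$ and denote the bridge by $\B_N^\Lambda$.

Equivalently, a path from $\emptyset$ to $\Lambda$ is a weakly increasing filling $\tau:\Lambda\to\{1,\dots,N\}$, where $\tau(x)$ is the step at which $x$ appears. Each pair $x<y$ with $\tau(x)=\tau(y)$ contributes the factor $\eps(y-x)$.

Our graded graph has levels $\G_N=\{\Lambda: Z_N(\Lambda)>0\}$ and edge weights $w(\mu/\lambda)$. Restricting fillings, we see that $\G_N$ is closed under taking subdiagrams. Here are the main examples.
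\begin{enumerate}
\item If $\eps(1,0)=0$ and all other values are $1$, we get the Gelfand--Tsetlin graph of nonnegative signatures, and $Z_N(\Lambda)=\operatorname{Dim}(\Lambda)$.
\item If $\eps(1,0)=0$, the steps are horizontal strips with weights $\prod_i f(\mu_i-\lambda_i)$. The rows are interlacing random walks.
\item If $\eps(a,b)=1$ for $a>0$, the points $\lambda_i(n)-i$ are ordered random walks with jump weights $f$.
\end{enumerate}
In the second example the generating function of the fillings of $(2,1)$ by $1,2$ is $f(2)t_1^2t_2+t_1t_2^2$. It is not symmetric unless $f(2)=1$.

A \emph{coherent system} is a sequence of probability measures $M_N$ on $\G_N$, consistent with the cotransition probabilities
$$
 p^\downarrow(\lambda\mid\mu)=\frac{Z_N(\lambda)\,w(\mu/\lambda)}{Z_{N+1}(\mu)},\qquad \lambda\in\G_N,\quad \mu\in\G_{N+1}.
$$
It defines a random infinite path $\lambda(n)$ starting at $\emptyset$, the \emph{up chain}. Given $\lambda(N),\lambda(N+1),\dots$, its first $N$ steps have law $\B_N^{\lambda(N)}$. Convergence of bridges or of coherent systems means convergence of the law of $\lambda(n)$ for each $n$.

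We use the following general facts, see \cite{DF} and \cite[Section 9]{Ol}. Every coherent system is a unique mixture of extreme ones. A system is extreme if and only if the tail $\sigma$--algebra of its up chain is trivial. The bridges $\B_N^{\lambda(N)}$ converge almost surely to the conditional law of the chain given the tail, and this law is extreme.

A coherent system is \emph{nondegenerate} if $M_1(\emptyset)>0$. If $\eps$ does not vanish, then $p^\downarrow(\emptyset\mid\mu)>0$ for all $\mu\in\G_2$, so every coherent system is nondegenerate. The same is true in the third example when $f>0$.

\section{Parameters of the boundary and the main theorem}

Let $m_f=\sup\{m:f(m)>0\}\in[1,\infty]$ and $F(z)=\sum_m f(m)z^m$. By log-concavity, for each $0<v<m_f$ there is a unique $z>0$ such that the law
$$
 \mathsf p_v(m)=f(m)z^m/F(z)
$$
has mean $v$. Put $A(v)=\log F(z)$ and $A(0)=0$. The function $A$ is continuous, $A(v)\sim v$ as $v\to0$, and $A(v)\to\infty$ as $v\to m_f$. Define $m_g$ and $B(v)$ in the same way from $g$.

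Let $\Omega$ be the set of triples $\omega=(\alpha,\beta,\delta)$ such that
$$
 m_f>\alpha_1\ge\alpha_2\ge\dots\ge0,\qquad m_g>\beta_1\ge\beta_2\ge\dots\ge0,
$$
$$
 \gamma:=\delta-\sum_i\alpha_i-\sum_j\beta_j\ge0,
$$
with the topology of coordinatewise convergence. Define $\rho(\omega)$ by
$$
 \log\rho(\omega)=\gamma+\sum_iA(\alpha_i)+\sum_jB(\beta_j).
$$
For a diagram $\Lambda$ set
$$
 \pi_N(\Lambda)=\bigl((\Lambda_i/N)_{i\ge1},\ (\Lambda'_j/N)_{j\ge1},\ |\Lambda|/N\bigr).
$$
In limit statements $\Lambda$ depends on $N$, and $N$ may run over a subsequence. Every $\omega\in\Omega$ is a limit of some $\pi_N(\Lambda)$. To see this, take the union of the rows $\lfloor\alpha_iN\rfloor$ and the columns $\lfloor\beta_jN\rfloor$ with $i,j\le N^{1/4}$, and of a square of side $\lfloor\sqrt{\gamma N}\rfloor$.

\begin{theorem}\label{main}
For every $\eps$ there are coherent systems $M^\omega$, $\omega\in\Omega$, with the following properties.
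\begin{enumerate}
\item[(i)] If $\pi_N(\Lambda)\to\omega\in\Omega$, then $\Lambda\in\G_N$ for large $N$, and $\B_N^\Lambda$ converges to $M^\omega$. Conversely, if $\B_N^\Lambda$ converges to a nondegenerate coherent system, then $\pi_N(\Lambda)$ converges in $\Omega$.
\item[(ii)] For the up chain of $M^\omega$ we have $\pi_n(\lambda(n))\to\omega$ almost surely. Its steps are idle independently of each other, with probability $1/\rho(\omega)$.
\item[(iii)] The map $\omega\mapsto M^\omega$ is a homeomorphism of $\Omega$ onto the set of nondegenerate extreme coherent systems.
\end{enumerate}
\end{theorem}

{\bf Remark.} For the ordinary Gelfand--Tsetlin graph $m_f=\infty$, $m_g=1$, and $1/\rho(\omega)=e^{-\gamma}\prod_j(1-\beta_j)/\prod_i(1+\alpha_i)$. This is the constant term of the Edrei--Voiculescu function of $\omega$.

{\bf Remark.} The condition $\beta_1<m_g$ cannot be dropped in (i). In the second example let $0<f(2)<1$, and let $\Lambda$ have two columns. If $\Lambda'=(N,N)$, then $\lambda(1)=(2)$. If $\Lambda'=(N,N-1)$, the second column pauses once, at step $n$ with probability proportional to $f(2)^{n-1}$. Hence $\lambda(1)=(1)$ with probability tending to $1-f(2)$. The two sequences have the same frequencies and different limits.

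\section{Monotonicity}

Paths with $N$ steps inside a fixed diagram form a finite distributive lattice under the stepwise union and intersection.

\begin{lemma}\label{mono}
\begin{enumerate}
\item[(a)] Let $\kappa\subset\tilde\kappa$ and $\Lambda\subset\tilde\Lambda$. The $N$--step bridge from $\kappa$ to $\Lambda$ is stochastically smaller than the one from $\tilde\kappa$ to $\tilde\Lambda$, provided both exist.
\item[(b)] Let $\Lambda\subset\tilde\Lambda\in\G_N$ and $Z_{N-n}(\Lambda)>0$. The total variation distance between the laws of $\lambda(n)$ under $\B_N^\Lambda$ and $\B_N^{\tilde\Lambda}$ is at most
$$
 1-\frac{Z_{N-n}(\tilde\Lambda)/Z_N(\tilde\Lambda)}{Z_{N-n}(\Lambda)/Z_N(\Lambda)}.
$$
\item[(c)] The sequence $N\mapsto Z_N(\Lambda)$ is nondecreasing and log-concave.
\end{enumerate}
\end{lemma}
\begin{proof}
Two cells $x<y$ both lie in $\mu/\lambda$ if and only if $x\notin\lambda$ and $y\in\mu$. Let $a,b$ be the indicators of these two conditions for one step, and $\tilde a,\tilde b$ those for another. For the union and the intersection of the two steps, the total exponent of $\eps(y-x)$ is
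$$
 \min(a,\tilde a)\max(b,\tilde b)+\max(a,\tilde a)\min(b,\tilde b)\le ab+\tilde a\tilde b.
$$
As $\eps\le1$, the weight $W$ of a path is log-supermodular. The four functions theorem \cite{AD} then gives, for any two sets of paths,
\begin{equation}\label{AD}
 W(\mathcal A)\,W(\mathcal B)\le W(\mathcal A\vee\mathcal B)\,W(\mathcal A\wedge\mathcal B).
\end{equation}
Here $\mathcal A\vee\mathcal B$ and $\mathcal A\wedge\mathcal B$ consist of all pairwise unions and intersections.

For (a), let $\mathcal A$ consist of the paths from $\kappa$ to $\Lambda$ in a given increasing event, and $\mathcal B$ of all paths from $\tilde\kappa$ to $\tilde\Lambda$.

For (b), note that idle steps can be deleted, so that
\begin{equation}\label{idle}
 \B_N^\Lambda\{\text{$k$ prescribed steps are idle}\}=Z_{N-k}(\Lambda)/Z_N(\Lambda).
\end{equation}
Let $\mathcal A$ consist of the paths to $\Lambda$ with $\lambda(n)=\kappa$, and $\mathcal B$ of the paths to $\tilde\Lambda$ with $\lambda(n)=\emptyset$. Then \eqref{AD} gives $\B_N^{\tilde\Lambda}\{\lambda(n)=\kappa\}\ge r\,\B_N^\Lambda\{\lambda(n)=\kappa\}$ for all $\kappa$, where $r$ is the fraction in the statement.

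In (c), monotonicity follows from \eqref{idle}. Let $\mathcal A$ consist of all paths to $\Lambda$ with $N+1$ steps, and $\mathcal B$ of those whose first and last steps are idle. The last step of a union and the first step of an intersection are idle. Hence $Z_{N+1}Z_{N-1}\le Z_N^2$.
\end{proof}

\begin{lemma}\label{mass}
Let $\Lambda\in\G_N$ and $Z_N(\Lambda)\le R\,Z_{N-1}(\Lambda)$. Then $|\Lambda|\le2RN$, and
$$
 \B_N^\Lambda\{|\lambda(n)|>4Rn\}\le e^{-n},\qquad n\le N.
$$
\end{lemma}
\begin{proof}
Fix $j_1,\dots,j_n\ge0$, and let $\theta_s=\lambda(s)/\lambda(s-1)$. Order the cells of $\theta_s$ lexicographically and cut them into $j_s+1$ consecutive, possibly empty, pieces. This produces distinct paths with $N+\sum j_s$ steps, and by \eqref{sub} it does not decrease the weight. Using Lemma \ref{mono}(c) we get
$$
 \E\prod_{s=1}^n\binom{|\theta_s|+j_s}{j_s}\le\frac{Z_{N+\sum j_s}(\Lambda)}{Z_N(\Lambda)}\le R^{\sum j_s}.
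$$
Multiply by $u^{\sum j_s}$ with $u=1/(2R)$ and sum over all $j_s$. Since $\sum_j\binom{k+j}{j}u^j=(1-u)^{-k-1}\ge e^{uk}$, we obtain $\E\,e^{|\lambda(n)|/2R}\le2^n$. Both claims follow.
\end{proof}

\section{Motion of rows and columns}

We first show that each row follows a straight line, with an error which is uniform in the index of the row.

\begin{lemma}\label{onescale}
Fix $C_0$ and $\bar v<m_f$. There is a constant $C$ such that for all $\Lambda\in\G_N$ with $|\Lambda|\le C_0N$ and $\Lambda_1\le\bar vN$, all $i$ and all $n\le N$,
$$
 \B_N^\Lambda\Bigl\{\bigl|\lambda_i(n)-\tfrac nN\Lambda_i\bigr|>C\Lambda_i^{3/4}N^{1/8}\Bigr\}\le2e^{-\sqrt N}.
$$
\end{lemma}
\begin{proof}
Put $\ell=\Lambda_i$, $v=\ell/N$, $u=\ell/\sqrt N$ and $D=\ell^{3/4}N^{1/8}=u^{3/4}\sqrt N$. If $u\le u_0$, then $\ell\le u_0^{1/4}D$ and there is nothing to prove. So we may assume that $u$ exceeds a large constant.

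We begin with the upper bound for $\lambda_i(n)$. Put $d=\lceil u^{3/4}\rceil$, $k_0=\lceil\sqrt N\rceil$ and $b=\lceil C_0\sqrt N\rceil$. For $k\ge k_0$ define diagrams $\kappa\subset\tilde\Lambda$ as follows:
\begin{itemize}
\item for $r<i$, both $\kappa_r$ and $\tilde\Lambda_r$ equal one large constant;
\item for $i\le r<i+k$, $\kappa_r=b+(i+k-r)d$ and $\tilde\Lambda_r=\kappa_r+\ell$;
\item for $r\ge i+k$, $\kappa_r=\tilde\Lambda_r=\Lambda_r$.
\end{itemize}
These are diagrams because $\Lambda_{i+k}\le C_0N/k\le b$, and we have $\Lambda\subset\tilde\Lambda$. The skew shape $\tilde\Lambda/\kappa$ consists of $k$ rows of length $\ell$, each shifted by $d$ from the next. Denote $Y_k=Z_N(\tilde\Lambda/\kappa)$.

Let $S_n$ be the random walk with steps $\mathsf p_v$, and let $U=z^{-\ell}F(z)^N$, with $z$ as in the definition of $\mathsf p_v$. The weight of a one-row path from $0$ to $\ell$ equals $U$ times its probability for this walk. Hence $Y_k\le U^k$ by \eqref{sub}. Put
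$$
 q=\mathsf P\Bigl\{S_N=\ell,\ \max_{n\le N}|S_n-vn|\le d/4\Bigr\}.
$$
If each of the $k$ rows follows a trajectory from this event, then all steps are horizontal strips, because $v\le d/2$. Therefore $Y_k\ge(qU)^k$. It follows that $Y_{2k_0}/Y_{k_0}\ge(q^2U)^{k_0}$, and we can choose $k\in(k_0,2k_0]$ with $Y_k\ge q^2U\,Y_{k-1}$.

For this $k$ consider the bridge from $\kappa$ to $\tilde\Lambda$. Separate its row $i$ from the other rows by \eqref{sub}. The probability that this row gains more than $vn+D$ cells in the first $n$ steps is then at most
$$
 \frac{U\,\mathsf P\{S_n>vn+D\}\,Y_{k-1}}{Y_k}\le q^{-2}\,\mathsf P\{S_n>vn+D\}.
$$
By Lemma \ref{walk} the right side is at most
$$
 2\exp\bigl(\sqrt N\,(C_1u^{1/4}\log u-c_1u^{1/2})\bigr)\le e^{-\sqrt N}.
$$
The row starts at $b+kd=O(D)$, so Lemma \ref{mono}(a) gives the upper bound.

For the lower bound, Lemma \ref{mono}(a) allows us to replace $\Lambda$ by its $i\times\ell$ subrectangle. Rotate the rectangle by $180^\circ$ and replace $\tau$ by $N+1-\tau$. This preserves the bridge and turns $\ell-\lambda_i(n)$ into $\lambda_1(N-n)$. It remains to apply the upper bound.
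\end{proof}

The errors of Lemma \ref{onescale} are summable over dyadic scales. This lets us pass from level $N$ to levels of bounded height.

\begin{proposition}\label{allscales}
Fix $R$ and $\bar v<m_f$. There is a constant $C$ with the following property. Let $\Lambda\in\G_N$, $Z_N(\Lambda)\le R\,Z_{N-1}(\Lambda)$, $\Lambda_1\le\bar vN$ and $1\le n\le N$. Then, with $\B_N^\Lambda$--probability at least $1-Cn^{-2}$,
$$
 \bigl|(\lambda_i(n)/n)^{1/4}-(\Lambda_i/N)^{1/4}\bigr|\le Cn^{-1/8}\quad\text{for all }i.
$$
\end{proposition}
\begin{proof}
We may assume that $n$ is large. Choose $\bar v'\in(\bar v,m_f)$. List $N$ and the numbers $2^an<N$, $a\ge0$, in decreasing order as $N=N_0>N_1>\dots>N_J=n$. By Lemma \ref{mass}, $|\lambda(N_j)|\le4RN_j$ for all $j$, outside an event of probability $\sum_je^{-N_j}$.

Condition on $\lambda(N_j)$, and suppose that $|\lambda(N_j)|\le4RN_j$ and $\lambda_1(N_j)\le\bar v'N_j$. Apply Lemma \ref{onescale} to each nonempty row. Write $a_j=(\lambda_i(N_j)/N_j)^{1/4}$. Outside an event of probability $8RN_je^{-\sqrt{N_j}}$ we have, for all $i$,
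$$
 a_j^3\,|a_{j+1}-a_j|\le|a_{j+1}^4-a_j^4|\le C_1a_j^3N_j^{-1/8}.
$$
Hence $|a_{j+1}-a_j|\le C_1N_j^{-1/8}$; this also holds for empty rows. The sum of these errors is $O(n^{-1/8})$. In particular, the condition $\lambda_1(N_j)\le\bar v'N_j$ propagates along $j$. The exceptional probabilities add up to $O(n^{-2})$.
\end{proof}

\section{Probability of an idle step}

\begin{proposition}\label{ratio}
If $\pi_N(\Lambda)\to\omega\in\Omega$, then $\Lambda\in\G_N$ for large $N$, and for every fixed $k$
$$
 Z_{N-k}(\Lambda)/Z_N(\Lambda)\to\rho(\omega)^{-k}.
$$
\end{proposition}

We need two lemmas. Let $\mathcal O(\Lambda)$ be the order polytope of $\Lambda$, i.e. the set of weakly increasing functions $\Lambda\to[0,1]$, see \cite{St}.

\begin{lemma}\label{volume}
Let $m=|\Lambda|$, $r=\Lambda_1+\Lambda_1'$ and $L\ge r$. Then
$$
 (L-r)^m\operatorname{vol}\mathcal O(\Lambda)\le Z_L(\Lambda)\le(L+r)^m\operatorname{vol}\mathcal O(\Lambda).
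$$
\end{lemma}
\begin{proof}
Let $a_L$ and $b_L$ be the numbers of strictly and of weakly increasing fillings of $\Lambda$ by $1,\dots,L$. Strict fillings have weight $1$, so $a_L\le Z_L\le b_L$. Attaching to a filling the cube $\prod_x(\tau(x)-1,\tau(x)]$, we get $a_L\le L^m\operatorname{vol}\mathcal O(\Lambda)\le b_L$. Finally, the map $\tau(i,j)\mapsto\tau(i,j)+i+j-2$ shows that $b_L\le a_{L+r}$.
\end{proof}

\begin{lemma}\label{peel}
Let $\pi_N(\Lambda)\to\omega\in\Omega$ with $\alpha_1>0$, and let $\bar\Lambda=(\Lambda_2,\Lambda_3,\dots)$. Let $L'/N\to s'$ and $L/N\to s$, where $0<s'<s$ and $\alpha_1/s'<m_f$. Then for large $N$
$$
 \tfrac12\,Z_{L'}((\Lambda_1))\,Z_{L'}(\bar\Lambda)\le Z_L(\Lambda)\le Z_L((\Lambda_1))\,Z_L(\bar\Lambda).
$$
\end{lemma}
\begin{proof}
The upper bound follows from \eqref{sub}. For the lower bound we may assume $Z_{L'}(\bar\Lambda)>0$. Take independent $L'$--step bridges to $(\Lambda_1)$ and to $\bar\Lambda$. Run the first in row $1$ during the first $L'$ steps. Run the second in the rows below during the last $L'$ steps.

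By Lemma \ref{onescale}, with probability tending to $1$ the first rows of both bridges stay within $o(N)$ of straight lines. Since $\Lambda_2\le\Lambda_1$, $\alpha_1>0$ and the delay $L-L'$ is of order $N$, we then have $\lambda_2(n+1)\le\lambda_1(n)$ for all $n$. On this event the two bridges form a path to $\Lambda$. No cell of row $1$ appears together with a comparable cell of another row, so the weight of this path is the product of the two weights.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ratio}]
Let $I\subset(1/2,2)$ be a small open interval around $1$, such that $\alpha_1/s<m_f$ and $\beta_1/s<m_g$ on its closure. Below $L/N\to s\in I$. If $\alpha_i>0$, then Lemma \ref{walk}(c) gives
$$
 \frac1N\log Z_L((\Lambda_i))\to\inf_{z>0}\bigl(s\log F(z)-\alpha_i\log z\bigr).
$$
The derivative of the right side in $s$ is $A(\alpha_i/s)$.

Fix a small $\eta>0$. Remove from $\Lambda$ the finitely many rows with $\alpha_i>\eta$, and then the columns with $\beta_j>\eta$. The remaining diagram $\Lambda^\circ$ satisfies $\Lambda^\circ_1+(\Lambda^\circ)'_1\le3\eta N$ for large $N$, and
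$$
 \frac{|\Lambda^\circ|}N\to\delta_\eta=\delta-\sum_{\alpha_i>\eta}\alpha_i-\sum_{\beta_j>\eta}\beta_j.
$$
Apply Lemma \ref{peel} to each removed row and column, with the successive values of $s'$ arbitrarily close to $s$. Apply Lemma \ref{volume} to $\Lambda^\circ$. We find that $Z_L(\Lambda)>0$ for large $N$, and
$$
 \limsup_{N\to\infty}\Bigl|\frac1N\log\frac{Z_L(\Lambda)}{N^{|\Lambda^\circ|}\operatorname{vol}\mathcal O(\Lambda^\circ)}-\Phi_\eta(s)\Bigr|\le C\eta.
$$
Here $C$ does not depend on $\eta$, and $\Phi_\eta$ is a function with derivative
$$
 \Phi_\eta'(s)=\sum_{\alpha_i>\eta}A(\alpha_i/s)+\sum_{\beta_j>\eta}B(\beta_j/s)+\delta_\eta/s.
$$
As $\eta\to0$, this derivative tends to $\log\rho(\omega/s)$ uniformly on $I$. The normalization under the logarithm does not depend on $L$. Hence, if $L_1/N\to s_1\in I$ and $L_2/N\to s_2\in I$, then
$$
 \frac1N\log\frac{Z_{L_2}(\Lambda)}{Z_{L_1}(\Lambda)}\to\int_{s_1}^{s_2}\log\rho(\omega/s)\,ds.
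$$
The integrand is continuous, and $\log Z_L(\Lambda)$ is concave in $L$ by Lemma \ref{mono}(c). Therefore $\log Z_L(\Lambda)-\log Z_{L-1}(\Lambda)\to\log\rho(\omega)$ whenever $L/N\to1$.
\end{proof}

\section{Shape of a typical diagram}

Dilate the Vershik--Kerov--Logan--Shepp region \cite{VK77,LS} to area $m$, and let $\V(m)$ be the diagram formed by the cells inside it. It has $m+O(\sqrt m)$ cells, and its rows and columns are not longer than $2\sqrt m$.

We use the following theorem of Biane \cite[Section 1.5]{Bi}. Consider diagrams with $m\to\infty$ cells whose rows and columns are not longer than $K\sqrt m$. Suppose that, rescaled by $m^{-1/2}$, they converge to a continuous diagram whose transition measure has free cumulants $R_k$. Fix $0<t<1$. In a uniformly random standard tableau of such a shape, the entries $1,\dots,\lfloor tm\rfloor$ fill a diagram $\kappa$. Rescaled by $(tm)^{-1/2}$, the profile of $\kappa$ converges uniformly, in probability, to the continuous diagram with free cumulants $t^{k/2-1}R_k$.

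Here $R_1=0$, $R_2=1$ and $|R_k|\le(CK)^k$. So as $t\to0$ the limit tends to the diagram of the semicircle law, which is the Vershik--Kerov--Logan--Shepp shape. The convergence is uniform for fixed $K$. By compactness, for all $K,\eta>0$ and every sufficiently small $t$,
\begin{equation}\label{biane}
 \E\,|\V(tm)\setminus\kappa|\le\eta\,tm
\end{equation}
for all large $m$ and all shapes with rows and columns not longer than $K\sqrt m$.

\begin{lemma}\label{core}
For all $K,\gamma,\eta>0$ there is an integer $T$ with the following property. Let $N=Tn$, and let $\Lambda$ have $m=\lfloor\gamma N\rfloor$ cells, with $\Lambda_1,\Lambda_1'\le K\sqrt N$. Then, uniformly in $\Lambda$,
$$
 \B_N^\Lambda\{|\V(\gamma n)\setminus\lambda(n)|>\eta n\}\to0,\qquad n\to\infty.
$$
\end{lemma}
\begin{proof}
Put $\Psi(\kappa)=|\V(\gamma n)\setminus\kappa|$ and $r=\Lambda_1+\Lambda_1'$. Let $\sigma$ be a uniformly random point of $(N+r)\,\mathcal O(\Lambda)$, and let $\kappa(s)=\{x:\sigma(x)\le s\}$.

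To a weakly increasing filling $\tau$ attach the unit cube of the strict filling $\tau(i,j)+i+j-2$, as in Lemma \ref{volume}. These cubes are disjoint and lie in $(N+r)\,\mathcal O(\Lambda)$. On the cube of $\tau$ we have $\sigma>\tau-1$, hence $\kappa(n)\subset\lambda(n)$. All weights are at most $1$, so Lemma \ref{volume} gives
\begin{equation}\label{compare}
 \B_N^\Lambda\{\Psi(\lambda(n))>\eta n\}\le\Bigl(\frac{N+r}{N-r}\Bigr)^m\,{\rm Prob}\{\Psi(\kappa(n))>\eta n\}.
\end{equation}
The first factor on the right is $e^{O(\sqrt n)}$. We show that the second is at most $e^{-cn}$.

The relative order of the values of $\sigma$ is a uniform standard tableau. Independently of it, the set of values is a uniform sample of size $m$ from $[0,N+r]$. Thus $|\kappa(n)|$ is binomial with mean $\gamma n+O(\sqrt n)$. By \eqref{biane} we can choose $T$ so that $\E\,\Psi(\kappa(n))\le\eta n/2$ for large $n$.

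As $s$ decreases from $N+r$ to $n$, $\kappa(s)$ is a Markov process which loses one cell at a time, at total rate $|\kappa(s)|/s\le m/n$. Given $\kappa(s)=\kappa$, the restriction of $\sigma$ to $\kappa$ is uniform on $s\,\mathcal O(\kappa)$. Set
$$
 H(\kappa,s)=\E\bigl[\Psi(\kappa(n))\mid\kappa(s)=\kappa\bigr].
$$
Let $\kappa^-\subset\kappa$ differ by one cell. Lemma \ref{mono}(a) with $\eps\equiv1$, in the limit of many steps, couples the two conditional laws of $\kappa(n)$ so that one diagram contains the other. Their expected sizes differ by $n/s\le1$. Hence $|H(\kappa,s)-H(\kappa^-,s)|\le1$.

So $H(\kappa(s),s)$ is a martingale of finite variation with jumps at most $1$. Its predictable quadratic variation is at most $(N+r)m/n=O(n)$. Bernstein's inequality for such martingales \cite{vdG} gives ${\rm Prob}\{\Psi(\kappa(n))>\eta n\}\le e^{-cn}$. Now \eqref{compare} finishes the proof.
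\end{proof}

Suppose that $\pi_N(\Lambda)\to\omega\in\Omega$. By Proposition \ref{ratio} and Lemma \ref{mass}, the laws of $\lambda(n)$ under $\B_N^\Lambda$ are tight for each $n$. Every subsequential limit of the bridges is therefore a coherent system. We call it an \emph{$\omega$--limit}.

\begin{proposition}\label{shape}
The up chain of any $\omega$--limit has property (ii) of Theorem \ref{main}. Moreover, $|\V(\gamma n)\setminus\lambda(n)|/n\to0$ in probability.
\end{proposition}
\begin{proof}
The statement about idle steps follows from \eqref{idle} and Proposition \ref{ratio}. Proposition \ref{allscales} and Lemma \ref{mass} pass to the limit. By the Borel--Cantelli lemma, almost surely for all large $n$ we have $|\lambda(n)|=O(n)$ and
\begin{equation}\label{rows}
 \bigl|(\lambda_i(n)/n)^{1/4}-\alpha_i^{1/4}\bigr|\le Cn^{-1/8},\qquad
 \bigl|(\lambda'_j(n)/n)^{1/4}-\beta_j^{1/4}\bigr|\le Cn^{-1/8}
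\end{equation}
for all $i$ and $j$.

Next we find the size. Let $e_n=Z_{n-1}(\lambda(n))/Z_n(\lambda(n))$. By \eqref{idle}, this is the conditional probability that the first step is idle, given $\lambda(n),\lambda(n+1),\dots$. So $e_n$ is a reverse martingale. It is also the conditional expectation of the proportion of idle steps among the first $n$. The law of large numbers gives $e_n\to1/\rho(\omega)$ in $L^1$, and hence almost surely. If $\delta'$ is a limit point of $|\lambda(n)|/n$, then Proposition \ref{ratio} gives $\rho(\alpha,\beta,\delta')=\rho(\alpha,\beta,\delta)$. Thus $\delta'=\delta$, and (ii) is proved.

For the last claim let $0<\eta<\gamma/3$; the case $\gamma=0$ is trivial. By \eqref{rows}, for large $N$ and all $i$,
$$
 \lambda_i(N)\le(1+\eta/\delta)\,\alpha_iN+C_\eta\sqrt N,
$$
and likewise for columns. Take $k=\lceil\zeta\sqrt N\rceil$ with a small constant $\zeta>0$. Then the first $k$ rows and the first $k$ columns of $\lambda(N)$ contain at most $(\delta-\gamma+2\eta)N$ cells.

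Remove them and translate the rest to the origin. For large $N$ we get a subdiagram of $\lambda(N)$ with at least $(\gamma-3\eta)N$ cells. Its rows and columns are not longer than $|\lambda(N)|/k\le K\sqrt N$, where $K=(\delta+1)/\zeta$. Shrink it to exactly $\lfloor(\gamma-3\eta)N\rfloor$ cells, and take $N=Tn$ with $T$ from Lemma \ref{core}. By that lemma and Lemma \ref{mono}(a), with probability tending to $1$,
$$
 |\V((\gamma-3\eta)n)\setminus\lambda(n)|\le\eta n.
$$
Then $|\V(\gamma n)\setminus\lambda(n)|\le5\eta n$, and $\eta$ is arbitrary.
\end{proof}

\section{Proof of the main theorem. Doob $h$--transforms}

\begin{proof}[Proof of Theorem \ref{main}]
We first show that there is only one $\omega$--limit. Let $\lambda(N)$ and $\tilde\lambda(N)$ be independent up chains of two $\omega$--limits. Fix $k$. By Proposition \ref{shape}, up to $o(N)$ cells in probability, both diagrams contain the rows of lengths $\alpha_1N,\dots,\alpha_kN$, the columns of lengths $\beta_1N,\dots,\beta_kN$, and $\V(\gamma N)$. These pieces overlap in $O(\sqrt N)$ cells. As $k$ is arbitrary,
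$$
 |\lambda(N)\cap\tilde\lambda(N)|\ge\delta N-o(N)
$$
in probability. Both diagrams have $\delta N+o(N)$ cells, so their union $\mu(N)$ satisfies $\pi_N(\mu(N))\to\omega$ in probability. Pass to a subsequence along which this holds almost surely.

Fix $n$. By Lemma \ref{mono}(b) and Proposition \ref{ratio}, the level $n$ marginals of $\B_N^{\lambda(N)}$ and of $\B_N^{\tilde\lambda(N)}$ are at distance $o(1)$ from that of $\B_N^{\mu(N)}$. Taking expectations, we see that the two $\omega$--limits coincide on level $n$.

Denote the unique $\omega$--limit by $M^\omega$. We have proved the first half of (i), and (ii) is contained in Proposition \ref{shape}. By (ii), the systems $M^\omega$ are nondegenerate and pairwise distinct.

Now let $\B_N^\Lambda$ converge to a nondegenerate system $M$. Then $Z_{N-1}(\Lambda)/Z_N(\Lambda)$ tends to $M_1(\emptyset)>0$, and $|\Lambda|=O(N)$ by Lemma \ref{mass}. Let $\omega$ be a coordinatewise limit point of $\pi_N(\Lambda)$. For $0<v<\min(\alpha_1,m_f)$, compare $\Lambda$ with the single row $(\lfloor vN\rfloor)$. Lemma \ref{mono}(a) and Proposition \ref{ratio} give $M_1(\emptyset)\le e^{-A(v)}$. Hence $\alpha_1<m_f$, and similarly $\beta_1<m_g$. So $\omega\in\Omega$ and $M=M^\omega$. This determines $\omega$, and (i) is proved.

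It remains to prove (iii). Under $M^\omega$ the bridges $\B_N^{\lambda(N)}$ converge almost surely to $M^\omega$, by (i) and (ii). Thus the tail is trivial and $M^\omega$ is extreme. Conversely, an extreme system is a limit of bridges. If it is nondegenerate, it equals some $M^\omega$ by (i).

Finally, given $\omega_k\in\Omega$, use (i) to choose $N_k\to\infty$ and $\Lambda^k$ such that $\pi_{N_k}(\Lambda^k)$ approaches $\omega_k$ and $\B_{N_k}^{\Lambda^k}$ approaches $M^{\omega_k}$. Applying (i) to this sequence, we see that $\omega_k\to\omega$ if and only if $M^{\omega_k}\to M^\omega$.
\end{proof}

\begin{corollary}\label{doob}
For each $\omega\in\Omega$ there is a function $h_\omega\ge0$ on Young diagrams such that $M^\omega_n(\lambda)=\rho(\omega)^{-n}Z_n(\lambda)h_\omega(\lambda)$. For $\rho\ge1$, the nonnegative solutions of
\begin{equation}\label{eigen}
 \sum_{\mu\supset\lambda}w(\mu/\lambda)\,h(\mu)=\rho\,h(\lambda),\qquad h(\emptyset)=1,
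\end{equation}
are exactly the mixtures of the functions $h_\omega$ with $\rho(\omega)=\rho$. The mixing measure is unique.
\end{corollary}
\begin{proof}
Let $\pi_N(\Lambda)\to\omega$ and $\lambda\in\G_n$. By (i) and Proposition \ref{ratio},
$$
 \frac{\rho(\omega)^nM_n^\omega(\lambda)}{Z_n(\lambda)}=\lim_{N\to\infty}\frac{Z_{N-n}(\Lambda/\lambda)}{Z_{N-n}(\Lambda)}.
$$
Replacing $(N,n)$ by $(N+1,n+1)$ shows that the left side does not depend on $n$. Call it $h_\omega(\lambda)$. The coherency relation becomes \eqref{eigen}.

Conversely, a solution $h$ defines a coherent system $\rho^{-n}Z_nh$ whose steps are idle independently with probability $1/\rho$. As in the proof of Proposition \ref{shape}, the conditional probability given the tail that the first step is idle equals $1/\rho$. So almost all extreme components are nondegenerate and have $\rho(\omega)=\rho$.
\end{proof}

Thus each up chain $M^\omega$ is a time-homogeneous Markov chain with transition probabilities $w(\mu/\lambda)h_\omega(\mu)/(\rho(\omega)h_\omega(\lambda))$. In the third example, Corollary \ref{doob} lists all Doob $h$--transforms of infinitely many ordered random walks started from the packed configuration.

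\section{Limit process}

In this section $\eps(1,0)=0$, so that the steps are horizontal strips and $f$ is an arbitrary log-concave sequence. Fix $p\ge1$ and $a,b>-1$. On the chamber $\mathcal W=\{1>x_1>\dots>x_p>0\}$ consider the Jacobi ensemble, with density
$$
 \nu(x)={\rm const}\cdot\prod_{i<j}(x_i-x_j)^2\prod_ix_i^a(1-x_i)^b.
$$
To $x\in\mathcal W$ attach the point $\omega(x)$ with $\alpha=0$, $\gamma=0$ and $\beta=(x_1,\dots,x_p,0,\dots)$. Set
$$
 M_N=\int_{\mathcal W}M_N^{\omega(x)}\,\nu(x)\,dx.
$$
These measures live on diagrams with at most $p$ columns. We record such a diagram by its column lengths $c=(c_1,\dots,c_p)$. By Theorem \ref{main}(ii), the law of $c/N$ under $M_N$ tends to $\nu$.

The \emph{up--down chain} $U^N(k)$ is the stationary Markov chain with law $M_N$ whose step is a step of the up chain followed by a step with probabilities $p^\downarrow$.

Let $J(t)$ be the stationary non-colliding Jacobi process of \cite{G}, with parameters $w'=a$ and $z'=b+p$ and with coordinates in decreasing order. Its generator is
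$$
 G=\nu^{-1}\sum_j\partial_j\,\nu\,x_j(1-x_j)\,\partial_j.
$$
The symmetric polynomials have a basis of eigenfunctions of $G$ and of the semigroup of $J$, see \cite[Section 6]{G}.

\begin{theorem}\label{jacobi}
For every $f$, the finite-dimensional distributions of the process $U^N(\lfloor tN^2\rfloor)/N$ converge to those of $J(t)$.
\end{theorem}

For $f\equiv1$ this is the main theorem of \cite{G}. Its proof there uses Hahn polynomials. We use Dirichlet forms instead, for which leading order asymptotics suffice.

\begin{lemma}\label{local}
Uniformly for $x=c/N$ in compact subsets of $\mathcal W$ and $\xi\in\{0,1\}^p$, the cotransition probabilities from level $N+1$ and the measures $M_N$ satisfy
$$
 p^\downarrow(c-\xi\mid c)=\prod_jx_j^{\xi_j}(1-x_j)^{1-\xi_j}+o(1),\qquad N^pM_N(c)\ge\nu(x)-o(1).
$$
\end{lemma}
\begin{proof}
The columns perform walks with steps $0$ and $1$. For any $p$ such walks let $I\in[0,1]$ be the weight of the corresponding path, and let $I=0$ if they do not form a path of diagrams. A step made from a position with $c_1>\dots>c_p$ is always allowed and has weight $1$.

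Let $\mathsf P_x$ be the law of independent Bernoulli walks with means $x_j$, and let $Q(x)=\mathsf E_xI$. By Hoeffding's inequality, the probability that the walks fail to be strictly ordered at some time after $n_0$ tends to $0$ as $n_0\to\infty$. This is uniform on compact subsets of $\mathcal W$. It also holds, uniformly in $N$, for independent uniform bridges to $c$, and their first $n_0$ steps approach $\mathsf P_x$. Hence $Q$ is continuous,
$$
 Z_N(c)=(Q(c/N)+o(1))\prod_j\binom N{c_j},
$$
and the up chain of $M^{\omega(x)}$ has law $I\,\mathsf P_x/Q(x)$. Here $Q>0$, because the walks can first move one at a time to well separated positions and then stay apart. The first claim follows.

For $y$ in a small neighbourhood of $c/N$, walks of law $\mathsf P_y$ started at $c$ stay strictly ordered with probability $1-o(1)$. Therefore
$$
 M_N^{\omega(y)}(c)=(1+o(1))\frac{Q(c/N)}{Q(y)}\prod_j\binom N{c_j}y_j^{c_j}(1-y_j)^{N-c_j}.
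$$
The product has integral $(N+1)^{-p}$ over $[0,1]^p$ and concentrates at $y=c/N$. Integrating against $\nu$ over the neighbourhood gives the second claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{jacobi}]
We regard functions of $c$ as functions of $c/N$. The transition operator $\Pi$ of $U^N$ is self-adjoint in $L^2(M_N)$, and $0\le\Pi\le1$. Its rescaled Dirichlet form is
$$
 \mathcal E_N(u,\tilde u)=N^2\langle u,(1-\Pi)\tilde u\rangle_N
 =N^2\,\E\operatorname{Cov}\bigl(u(\lambda(N)),\tilde u(\lambda(N))\mid\lambda(N+1)\bigr).
$$
Let $\phi$ be a symmetric polynomial with $G\phi=-E\phi$. We claim that
\begin{equation}\label{weak}
 \mathcal E_N(\phi,u_N)-E\,\langle\phi,u_N\rangle_N\to0
\end{equation}
whenever $\sup|u_N|$ and $\mathcal E_N(u_N,u_N)$ are bounded.

By Lemma \ref{local}, the difference quotients of $u_N$ are bounded in $L^2_{\rm loc}(\mathcal W)$. Passing to a subsequence, we may assume that $u_N$, extended as step functions, converge in $L^2_{\rm loc}$ to a bounded $u\in H^1_{\rm loc}$, and that the difference quotients converge weakly.

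Put $\Theta=\prod_jx_j(1-x_j)\prod_{i<j}(x_i-x_j)^2$ and $\chi_\eta=\chi(\Theta/\eta)$. Here $\chi$ is smooth, nondecreasing, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. By Lemma \ref{local}, for large $N$ the measure $M_{N+1}$ is the sum of the weights $(1-\eta)N^{-p}\chi_\eta\nu$ and a nonnegative remainder. The mass of the remainder tends to $0$ as $N\to\infty$ and then $\eta\to0$. Since $\phi$ is Lipschitz, so does its contribution to $\mathcal E_N(\phi,u_N)$, by the Cauchy--Schwarz inequality.

Write $\Gamma(\phi,u)=\sum_jx_j(1-x_j)\partial_j\phi\,\partial_ju$. By the first part of Lemma \ref{local}, the contribution of the main term converges to $1-\eta$ times
$$
 \int\chi_\eta\,\Gamma(\phi,u)\,\nu\,dx=E\int\chi_\eta\,\phi u\,\nu\,dx-\int u\,\Gamma(\phi,\chi_\eta)\,\nu\,dx.
$$
Since $\phi$ is symmetric, $\Gamma(\phi,\log\Theta)$ is a polynomial. Hence
$$
 \Gamma(\phi,\chi_\eta)=\chi'(\Theta/\eta)\,(\Theta/\eta)\,\Gamma(\phi,\log\Theta)
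$$
is uniformly bounded and vanishes for $\Theta>2\eta$. Letting $\eta\to0$ we get $\mathcal E_N(\phi,u_N)\to E\int\phi u\,\nu\,dx$. The same decomposition of $M_N$ gives $\langle\phi,u_N\rangle_N\to\int\phi u\,\nu\,dx$. This proves \eqref{weak}.

The functions $\Pi^k\phi$ and their Dirichlet forms are bounded uniformly in $k$ and $N$. So, by \eqref{weak}, the numbers $y_k=\langle\phi,\Pi^k\phi\rangle_N$ satisfy
$$
 N^2(y_k-y_{k+1})=Ey_k+o(1)
$$
uniformly in $k$. If $k/N^2\to t$, it follows that $y_k=e^{-Et}y_0+o(1)$, and
$$
 \|\Pi^k\phi-e^{-Et}\phi\|_N^2=y_{2k}-2e^{-Et}y_k+e^{-2Et}y_0\to0.
$$
By linearity, $\Pi^k$ approximates the semigroup of $J$ in $L^2(M_N)$ on every symmetric polynomial. These polynomials form an algebra preserved by the semigroup. So the Markov property and induction on the number of times give the convergence of all joint moments of symmetric polynomials. Such polynomials are dense in $C(\overline{\mathcal W})$, and the theorem follows.
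\end{proof}

\section{Appendix. Estimates for one random walk}

\begin{lemma}\label{walk}
Fix $\bar v<m_f$. Let $0<v\le\bar v$, let $\ell=vN$ be an integer, and let $S_n$ be the random walk with steps $\mathsf p_v$. There are positive constants $c,C,d_0$, depending only on $f$ and $\bar v$, such that:
\begin{enumerate}
\item[(a)] $\mathsf P\{|S_n-vn|\ge D\}\le2e^{-cD^2/\ell}$ for $n\le N$ and $0\le D\le\ell$;
\item[(b)] $\mathsf P\{S_N=\ell,\ \max_{n\le N}|S_n-vn|\le d/4\}\ge e^{-C(\ell/d)\log d}$ for $d_0\le d\le\ell$;
\item[(c)] $\mathsf P\{S_N=\ell\}\ge c/\sqrt\ell$ for $\ell\ge d_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The parameter $z$ of $\mathsf p_v$ is comparable to $v$ and stays away from the radius of convergence of $F$. Hence, uniformly in $v$,
$$
 \mathsf p_v(0)\ge c,\qquad \mathsf p_v(1)\ge cv,\qquad \mathsf p_v(m)\le Cve^{-cm}\quad(m\ge1).
$$
So $\log\mathsf Ee^{s(S_1-v)}\le Cvs^2$ for small $|s|$, which gives (a).

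The variance of a step is comparable to $v$, and its third absolute central moment is $O(v)$. Its characteristic function satisfies $|\varphi(t)|\le e^{-cvt^2}$ for $|t|\le\pi$. Fourier inversion therefore gives the local limit theorem as $nv\to\infty$, uniformly in $v$. In particular,
\begin{equation}\label{llt}
 \mathsf P\{S_n=k\}\ge c/\sqrt{nv}\quad\text{if $|k-nv|\le1$ and $nv$ is large enough.}
\end{equation}
This gives (c).

For (b) put $J=\lceil16\ell/d\rceil$ and $n_j=\lfloor jN/J\rfloor$, and require $S_{n_j}=\lfloor vn_j\rfloor$ for $j=1,\dots,J$. The numbers $v(n_{j+1}-n_j)$ lie between $d/17-\bar v$ and $d/16+\bar v$. By \eqref{llt}, our event has probability at least $(c/\sqrt d)^J$. The walk is nondecreasing, so on this event $|S_n-vn|\le d/16+\bar v+1\le d/4$ for all $n\le N$.
\end{proof}

\end{document}
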